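\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{lm}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rev}[1]{\overleftarrow{#1}}
\newcommand{\pl}{{+}}
\newcommand{\mi}{{-}}

\title[Universal dynamics in one-parameter families]
{Universal dynamics in one-parameter families of area-preserving maps with a quadratic homoclinic tangency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An area-preserving map is universal if its renormalized iterates approximate every area- and
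orientation-preserving embedding of the disc. We prove that every one-parameter family which
unfolds a quadratic homoclinic tangency generically has Newhouse intervals in which universal maps
are residual. In particular, there are universal quadratic H\'enon maps, and the standard map is
universal for a residual set of large parameters. The proof uses symmetric couples of tangencies to
produce limit families with more and more parameters.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about non-hyperbolic dynamics on surfaces goes back to the discovery by
Newhouse~\cite{N79} that homoclinic tangencies are dense in open sets of diffeomorphisms. These sets
are met by every one-parameter family that unfolds a quadratic tangency generically, and so they
occur in concrete models. For area-preserving maps the corresponding theory is due to Duarte. He
treated the standard map in~\cite{Du94} and general one-parameter unfoldings in~\cite{Du08}.

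The dynamics inside Newhouse regions is extremely rich. Gonchenko, Shilnikov and Turaev~\cite{GST93}
found that tangencies of every order are dense there. Turaev~\cite{Tu03} then introduced the notion
of a \emph{universal} area-preserving map. This is a map whose iterates, restricted to small discs
and written in suitable coordinates, approximate all area- and orientation-preserving embeddings of
the disc. The main result about such maps is the following.

\medskip
\noindent{\bf Universality Theorem} \cite{Tu03,GST07}. \emph{Every $C^\infty$ area-preserving surface
map with a homoclinic tangency can be $C^\infty$-approximated by universal maps. Universal maps form
a residual subset of the Newhouse regions in the space of area-preserving maps.}
\medskip

This theorem has been developed in several directions:
\begin{itemize}
\item It holds in the real-analytic category~\cite{GST07} and near elliptic points~\cite{GT10}.
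\item It has a non-conservative counterpart~\cite{Tu15}, and its proof is one of the ingredients in
the solution of Herman's positive entropy conjecture~\cite{BT19}.
\item Tangencies of high order have been constructed for billiards~\cite{Ca22}, and they have been
used to study universal dynamics in models of celestial mechanics~\cite{GM26}. See also~\cite{MT26}
for recent work on high order tangencies and universality.
\end{itemize}

The Universality Theorem differs from the theorems of Newhouse and Duarte in one essential respect.
Its proof unfolds tangencies of higher and higher order, and the number of parameters needed grows
without bound as the approximation improves. It therefore says nothing about a family that is given
in advance. This leaves the following question.

\medskip
\noindent{\bf Problem.} \emph{Does universal dynamics occur in a prescribed finite-parameter family?
Is the quadratic area-preserving H\'enon map, or the standard map, universal for some value of its
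parameter?}
\medskip

As far as we know, no universal polynomial map was known, and no universal member of the standard
family. We answer both questions affirmatively, and we show that one parameter is enough whenever it
unfolds a quadratic tangency generically.

The starting point is an idea of Delshams, M.~Gonchenko, S.~Gonchenko and L\'azaro~\cite{DGGL}, which
has a heteroclinic predecessor in~\cite{DGGLS}. In a reversible family, a symmetric couple of
quadratic tangencies costs only one parameter. Nevertheless, the rescaled return map along both
tangencies tends to a family with two parameters,
\begin{equation}\label{eq:H}
\bar x=\widetilde M+\tilde c\,x-y^2,\qquad \tilde c\,\bar y=-\widetilde M+y+\bar x^2 .
\end{equation}
Here $\widetilde M$ is the rescaled splitting parameter. The coefficient $\tilde c$ is determined by
the numbers of iterations spent near the saddle between the two passages. In~\cite{DGGL} the
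map~\eqref{eq:H} serves to find elliptic orbits.

We use it to \emph{gain a parameter}. If the orbit may visit two saddles with incommensurable
exponents, the available values of $\tilde c$ are dense. In the limit, $\tilde c$ becomes a free
parameter, and it can be spent on a second symmetric couple of tangencies. We prove that this step
can be repeated indefinitely: $N$ independent couples give a limit family which contains $N+1$
independent couples. In the end every composition of quadratic H\'enon maps is reached from the
one-parameter H\'enon family. No tangency of order higher than quadratic is used.

Some other tools are classical. We code orbits of the H\'enon map by sign sequences, as in
\cite{DN79,AA90}. The ratio of two saddle exponents is the modulus of Palis~\cite{Pa78}. Rescaling
along several rounds to a composition of H\'enon-like maps appears in~\cite{Tu15,BT19}. The last
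approximation step is of the kind introduced by Anders\'en and Lempert~\cite{AL92}.

Section~\ref{sec:main} gives the definitions and states Theorems~\ref{th:1}--\ref{th:4}.
Section~\ref{sec:prelim} constructs the orbit segments and the tangencies that we need.
Theorems~\ref{th:1} and~\ref{th:2} are proved in Sections~\ref{sec:p1} and~\ref{sec:p2}, and
Theorems~\ref{th:3} and~\ref{th:4} in Section~\ref{sec:p34}. Section~\ref{sec:ex} treats the H\'enon
and standard families.

\section{Setting and main results}\label{sec:main}

\subsection{The framework}

All maps are $C^\infty$. \emph{Symplectic} means area- and orientation-preserving. Let $\D$ be the
closed unit disc, and let $\cE$ be the space of symplectic embeddings $\D\to\R^2$ with the
$C^\infty$ topology.

Let $f$ be a symplectic diffeomorphism of a surface and let $D\subset\R^2$ be a closed disc. Let $Q$
be an embedding, with constant Jacobian, of an open disc containing $D$ into the surface. If $n\ge1$
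and $f^n(Q(D))$ lies in the image of $Q$, then $Q^{-1}\circ f^n\circ Q|_D$ is called a
\emph{renormalized iterate} of $f$ on $D$. The map $f$ is \emph{universal} if its renormalized
iterates on $\D$ are dense in $\cE$. These are the definitions of~\cite{Tu03,BT19}.

For a set $\cF$ of symplectic maps, $\cL(\cF)$ denotes the set of symplectic diffeomorphisms of
$\R^2$ which, on every closed disc, are $C^\infty$-limits of renormalized iterates of members of
$\cF$.

We consider smooth one-parameter families $\{f_\mu\}$ of symplectic surface diffeomorphisms
satisfying the following hypotheses:
\begin{itemize}
\item[\textsf{[A]}] The map $f_0$ has a saddle periodic orbit whose stable and unstable manifolds
have a quadratic tangency.
\item[\textsf{[B]}] The tangency unfolds generically. That is, the signed distance which measures its
splitting has non-zero derivative in $\mu$ at $\mu=0$.
\end{itemize}

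The limit maps in our construction are compositions of the symplectic maps
\[
h_{a,M}(x,p)=\Bigl(\frac{M-x^2-p}{a},\;ax\Bigr),\qquad a\neq0 .
\]
The area-preserving H\'enon map is $H_m=h_{1,m}$, and we put $\cH=\{H_m:\ 5.3<m<6\}$.

Given a sequence of coefficients $c=(a_j,M_j)_{j\in\Z}$, the relations
$(x_{j+1},p_{j+1})=h_{a_j,M_j}(x_j,p_j)$ are equivalent to $p_j=a_{j-1}x_{j-1}$ together with
\begin{equation}\label{eq:rec}
a_{j-1}x_{j-1}+a_jx_{j+1}+x_j^2-M_j=0 .
\end{equation}
We refer to the indices $j$ as \emph{sites}. If $c$ is $n$-periodic, we write
\[
H_c=h_{a_n,M_n}\circ\dots\circ h_{a_1,M_1}.
\]
The constant sequence $a_j=1$, $M_j=m$ is denoted by $c^m$. We call $c$ \emph{symmetric} if its
period is even and
\[
M_{1-j}=M_j,\qquad a_{-j}=a_j\qquad\text{for all } j .
\]
Then~\eqref{eq:rec} is invariant under the reflection $j\mapsto1-j$. The map~\eqref{eq:H} is the
symmetric recurrence of period $2$ with $(a_0,a_1)=(-\tilde c,1)$.

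\subsection{The results}

The first theorem says that the one-parameter H\'enon family generates reversible families with
arbitrarily many parameters.

\begin{theorem}\label{th:1}
If $c$ is symmetric and all $a_j$ are positive, then $H_c\in\cL(\cH)$.
\end{theorem}

The symmetry can then be discarded.

\begin{theorem}\label{th:2}
The restrictions to $\D$ of the maps in $\cL(\cH)$ are dense in $\cE$. Thus every symplectic
embedding of the disc is a $C^\infty$-limit of renormalized iterates of quadratic area-preserving
H\'enon maps.
\end{theorem}

The H\'enon family is itself a limit of return maps near any quadratic tangency. This gives the next
statement.

\begin{theorem}\label{th:3}
Let $\{f_\mu\}$ satisfy \textup{\textsf{[A,B]}} and let $\mu_0>0$. Then the renormalized iterates on
$\D$ of the maps $f_\mu$, $|\mu|<\mu_0$, are dense in $\cE$.
\end{theorem}

Finally, all these approximations can be realized at a single parameter value.

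\begin{theorem}\label{th:4}
Let $\{f_\mu\}$ satisfy \textup{\textsf{[A,B]}}. Every segment $[-\mu_0,\mu_0]$ contains open
intervals in which $f_\mu$ is universal for a residual set of $\mu$. This conclusion holds in every
open interval in which generically unfolding quadratic homoclinic tangencies are dense.
\end{theorem}

\begin{corollary}\label{cor}
The H\'enon map $H_m$ is universal for a residual set of $m$ in some open subinterval of $(5.3,6)$.
There is $K_0$ such that the standard map
\[
(x,y)\mapsto(2x-y+K\sin2\pi x,\;x)
\]
of the torus is universal for a residual set of $K\in(K_0,\infty)$.
\end{corollary}

\begin{remark}\rm
These statements concern Baire category. We make no claim about the Lebesgue measure of the set of
universal parameters, and we do not exhibit an explicit one.
\end{remark}

\section{Preliminary geometric and analytic constructions}\label{sec:prelim}

We begin with the formal properties of $\cL$.

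\begin{lm}\label{lm:L}
The set $\cL(\cF)$ is closed under $C^\infty$ convergence on compact sets, and it is invariant under
conjugation by diffeomorphisms of $\R^2$ with constant Jacobian. If $\mathcal G\subset\cL(\cF)$, then
$\cL(\mathcal G)\subset\cL(\cF)$.
\end{lm}

\begin{proof}
The first two properties follow from the definition. For the third, let $Q^{-1}g^nQ$ be a
renormalized iterate on $D$ of some $g\in\mathcal G$. We may shrink the domain of $Q$ so that its
image is bounded. Take a disc $D_1$ whose interior contains the closure of this image and its first
$n$ iterates under $g$. Approximate $g$ on $D_1$ by $Q_1^{-1}f^kQ_1$ with $f\in\cF$. Then
$(Q_1Q)^{-1}f^{kn}(Q_1Q)$ is a renormalized iterate of $f$ on $D$, and it is as close as we wish to
$Q^{-1}g^nQ$.
\end{proof}

\subsection{Construction of the hyperbolic segments}

A \emph{word} is a sequence of signs $\sigma_1\dots\sigma_L$, with $8\le L\le\infty$, such that:
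\begin{itemize}
\item no two pluses are at distance $2$;
\item it begins with $\pl\mi\mi\mi$;
\item if it is finite, it ends with $\mi\mi\mi\pl$.
\end{itemize}
We look for solutions of~\eqref{eq:rec} at the sites $1,\dots,L$ with these signs and with boundary
values $x_0=\xi$, $x_{L+1}=\xi'$. If $L=\infty$, there is no $\xi'$. The construction can be
translated to any position, and it can be reflected. For a solution we define
\begin{equation}\label{eq:r}
r_0=0,\qquad r_j=\frac{-a_j}{2x_j+a_{j-1}r_{j-1}} .
\end{equation}

\begin{lm}\label{lm:seg}
There are $\eta>0$ and $\theta\in(0,1)$ with the following properties, uniformly in the word. Let
$\xi,\xi'\in\C$ be $\eta$-close to $[-\frac12,\frac12]$. Let $c$ be a complex sequence that is
$\eta$-close, in the supremum norm, to some $c^m$ with $m\in[5.3,6]$.
\begin{itemize}
\item[(a)] There is a unique solution with every $\sigma_jx_j$ in a fixed small neighbourhood of
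$[1.85,3.7]$. It is holomorphic in $(\xi,\xi',c)$ and real for real data. If $c=c^m$ and
$\xi,\xi'\in[-\frac12,\frac12]$, then $\sigma_jx_j\in[1.85,3.7]$.
\item[(b)] One has $\frac18\le|r_j|\le\frac3{10}$ for $j\ge1$, and
$|\partial x_j/\partial\xi|\le(\frac3{10})^j$.
\item[(c)] A change of the signs or of the boundary values at distance at least $T$ from the site $j$
changes $x_j$ and $r_j$ by $O(\theta^T)$.
\end{itemize}
\end{lm}

\begin{proof}
Solutions are the fixed points of the operator
\[
x_j\mapsto\sigma_j\sqrt{M_j-a_{j-1}x_{j-1}-a_jx_{j+1}} .
\]
Suppose first that $c=c^m$, that $\xi,\xi'\in[-\frac12,\frac12]$, and that
$\sigma_jx_j\in[1.85,3.7]$ for all $j$. Every site has at least one neighbour with the sign $-$.
Hence the radicand lies in
\[
[\,5.3-3.7+1.85,\ 6+7.4\,]=[3.45,\,13.4]\subset(1.85^2,\,3.7^2).
\]
So the operator preserves this box, and its Lipschitz constant in the supremum norm is at most
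$1/1.85$. For small $\eta$ it therefore preserves a small complex neighbourhood of the box and
contracts it by the factor $0.6$. This proves (a). The operator couples only neighbouring sites,
which gives (c) for $x_j$.

The bounds for $r_j$ follow by induction from $1/(3.7-0.3)<3/10$ and $1/(7.4+0.3)>1/8$. The
recursion~\eqref{eq:r} contracts in $r_{j-1}$, which gives (c) for $r_j$.

For a finite word, $y_j=\partial x_j/\partial\xi'$ solves
\begin{equation}\label{eq:lin}
a_{j-1}y_{j-1}+a_jy_{j+1}+2x_jy_j=0,
\end{equation}
with $y_0=0$ and $y_{L+1}=1$. Hence $y_j=r_jy_{j+1}$. The same argument for the reflected word gives
the bound for $\partial x_j/\partial\xi$. For infinite words we pass to the limit using (c).
\end{proof}

The same proof gives a unique solution for every bi-infinite sign sequence without two pluses at
distance $2$. We need two periodic solutions for $c=c^m$:
\begin{itemize}
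\item the fixed point $x=-1-\sqrt{1+m}$, with the repeating block $\mi$;
\item the orbit $\sqrt m,\sqrt m,-\sqrt m,-\sqrt m$, with the repeating block $\pl\pl\mi\mi$.
\end{itemize}
Their multipliers are $e^{\pm\ell_1}$ and $e^{\pm\ell_4}$, where
\begin{equation}\label{eq:ell}
\cosh\ell_1=1+\sqrt{1+m},\qquad \cosh\ell_4=1+8m^2 .
\end{equation}
Along a periodic solution, the product of the periodic values of $r_j$ over one period is the
multiplier of modulus less than $1$. Indeed, $y_j=r_jy_{j+1}$ defines a growing Floquet solution
of~\eqref{eq:lin}.

For a finite word we put
\[
F(\xi,\xi')=a_0x_1,\qquad G(\xi,\xi')=a_Lx_L,\qquad A(\xi,\xi')=a_0\,r_1\cdots r_L .
\]
The number $A$ measures the coupling between the two ends of the segment.

\begin{lm}\label{lm:A}
\mbox{}
\begin{itemize}
\item[(a)] $\partial_{\xi'}F=\partial_\xi G=A$. For real data the sign of $A$ is $(-1)^k$, where $k$
is the number of pluses in the word.
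\item[(b)] On a slightly smaller complex domain, the derivatives of $\log A$ with respect to
$\xi,\xi'$ are $O(1)$, and its derivative with respect to $c$ is $O(L)$.
\item[(c)] Let $c=c^m$, and let the word contain a run of $R$ consecutive blocks $\mi$. Lengthening
this run by one block adds $-\ell_1+O(\theta^R)$ to $\log|A|$. For a run of blocks $\pl\pl\mi\mi$
the same holds with $\ell_4$. Here $\theta<1$ may have been enlarged.
\end{itemize}
\end{lm}

\begin{proof}
We have seen that $\partial_{\xi'}F=a_0y_1=A$. Put $z_j=\partial x_j/\partial\xi$. The Wronskian
$a_j(y_jz_{j+1}-y_{j+1}z_j)$ does not depend on $j$, so $a_0y_1=a_Lz_L$. The sign of $r_j$ is
$-\sigma_j$. This proves (a).

Each $\log r_j$ is a bounded holomorphic function. By Lemma~\ref{lm:seg}(c), its oscillation in
$(\xi,\xi')$ is $O(\theta^j+\theta^{L-j})$. Now (b) follows from Cauchy's estimates.

For (c), insert the new block in the middle of the run. By Lemma~\ref{lm:seg}(c), the old factors
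$r_j$ change by a total amount that is exponentially small in $R$. The new factors are exponentially
close to those of the periodic solution.
\end{proof}

\subsection{Construction of the tangencies}

Let $\sigma=(\sigma^-,\sigma^+)$ be a pair of infinite words, and let $i\in\Z$. Put $x_i=\xi$.
Solve~\eqref{eq:rec} at all the other sites, with the sign $\sigma^\pm_j$ at the site $i\pm j$. Denote
by $g_i(\xi;c)$ the left-hand side of~\eqref{eq:rec} at the site $i$.

In the $(x_i,p_i)$-plane, $g_i$ is the vertical distance between the unstable curve with past
$\sigma^-$ and the stable curve with future $\sigma^+$. So a double zero of $g_i$ is a tangency of
these curves. For $c=c^m$ and $i=0$ we write
\[
v_j=\partial x_j/\partial\xi,\qquad j\in\Z .
\]
Then $v_0=1$, and Lemma~\ref{lm:seg}(b) gives
\begin{equation}\label{eq:v}
|v_j|\le(3/10)^{|j|},\qquad \sum_{j\ne0}|v_j|\le\frac67 .
\end{equation}

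\begin{lm}\label{lm:tan}
Let $m\in[5.3,6]$.
\begin{itemize}
\item[(a)] The function $g_i(\cdot\,;c^m)$ satisfies $g_i''>1$ on $[-\frac12,\frac12]$, and it has
its minimum at a point $\xi_*\in(0,0.3]$. Hence, for $c$ near $c^m$, it has a holomorphic critical
value $\Delta_i(c)$.
\item[(b)] At $c=c^m$, with $x_j$ and $v_j$ evaluated at $\xi_*$,
\begin{equation}\label{eq:mel}
d\Delta_i=\sum_{j\in\Z}v_j\bigl(x_{j-1}\,da_{i+j-1}+x_{j+1}\,da_{i+j}-dM_{i+j}\bigr).
\end{equation}
In particular, $\frac{d}{dm}\Delta_i(c^m)\le-\frac17$.
\item[(c)] There is a unique $m(\sigma)\in(5.3,6)$ with $\Delta_i(c^{m(\sigma)})=0$. It depends
continuously on $\sigma$ in the product topology.
\end{itemize}
\end{lm}

\begin{proof}
Take $i=0$. The linear operator in~\eqref{eq:lin} is symmetric, and it annihilates $v$ at all sites
except $0$. Differentiate the equations~\eqref{eq:rec} with respect to $c$, keeping $x_0$ fixed.
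Multiply the $j$-th equation by $v_j$ and sum. The terms containing variations of $x$ cancel, and we
obtain~\eqref{eq:mel}. Differentiating twice in $\xi$ instead, we get in the same way
\[
g_0''=2\sum_jv_j^3>1.8 .
\]
Moreover $g_0'=2\xi+v_1+v_{-1}$, and $v_{\pm1}\in[-0.3,0)$ because $x_{\pm1}>0$. Together
with~\eqref{eq:v}, this proves (a) and (b).

For (c) we check the signs of $\Delta_0$ at the two ends of the interval. Recall that
$g_0=\xi^2+x_1+x_{-1}-m$.

Let $m=5.3$ and $\xi\in[0,0.3]$. Then $x_3\le-\sqrt{5.3+3.7}=-3$ and $x_1\le\sqrt{5.3+3.7}=3$. Hence
$x_2\le-\sqrt{5.3}<-2.3$, and so $x_1\ge\sqrt{7.3}>2.7$. The same holds for $x_{-1}$. Therefore
$\Delta_0>0$.

Let $m=6$ and $\xi=0$. Then $x_1\ge\sqrt{7.85}>2.8$. Hence $x_2\ge-\sqrt{6.9}>-2.7$, and so $x_1<3$.
The same holds for $x_{-1}$. Therefore $\Delta_0<0$.

Uniqueness follows from (b), and continuity from Lemma~\ref{lm:seg}(c).
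\end{proof}

At $m=m(\sigma)$ the tangency is present at every site. Consider the deformation
\begin{equation}\label{eq:alt}
a_j=1+(-1)^j\delta,\qquad M_j=m .
\end{equation}
It is symmetric, and it corresponds to varying $\tilde c$ in~\eqref{eq:H}. By~\eqref{eq:mel}, at
$\delta=0$ and $m=m(\sigma)$,
\begin{equation}\label{eq:S}
\partial_\delta\Delta_i=(-1)^iS(\sigma),\qquad S(\sigma)=\sum_j(-1)^jv_j\,(x_{j+1}-x_{j-1}).
\end{equation}
If $S(\sigma)\ne0$, this deformation separates the tangencies at even sites from those at odd sites.

\begin{lm}\label{lm:choice}
There is a pair $\sigma$ such that $S(\sigma)\ne0$ and such that $\ell_4/\ell_1$ is irrational at
$m=m(\sigma)$.
\end{lm}

\begin{proof}
\emph{A difference formula.} Let two futures agree at the sites $1,\dots,T$ and differ at the site
$T+1$. Let $x$ and $x'$ be the corresponding solutions with the same $\xi$, and put $d=x-x'$. Then
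$d_0=0$, and $d$ solves~\eqref{eq:lin} with $2x_j$ replaced by $x_j+x_j'$. Hence
\begin{equation}\label{eq:diff}
d_1=d_{T+1}\,\tilde r_1\cdots\tilde r_T,\qquad 3\le|d_{T+1}|\le8 ,
\end{equation}
where $\tilde r_j$ is given by~\eqref{eq:r} with the same replacement. In particular, $d_1$ never
vanishes.

\emph{The orbit of period four.} Consider this orbit for the coefficients~\eqref{eq:alt}. Let $a$ be
the coefficient $a_j$ between two equal signs, and let $b$ be the coefficient between two opposite
signs. The orbit has the form $u,u,w,w$, where
\[
u+w=b-a,\qquad uw=b(b-a)-m .
\]
The trace of its monodromy matrix is
\[
\frac{16u^2w^2-4a^2(u^2+w^2)-8b^2uw+a^4+b^4}{a^2b^2}.
\]
For $a=1\pm\delta$ and $b=1\mp\delta$ this equals $16m^2+2\pm32m\delta+O(\delta^2)$. So the small
multiplier $\lambda(\delta,m)$ satisfies
\[
\partial_\delta\log\lambda(0,m)\neq0 .
\]

\emph{$S$ is not identically zero.} Fix $\sigma^-$, and consider the futures
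\[
\pl\mi\mi\mi(\pl\pl\mi\mi)^\infty\qquad\text{and}\qquad
\pl\mi\mi\mi(\pl\pl\mi\mi)^k(\mi)^\infty .
\]
We mark the corresponding objects, taken at the site $0$, by the indices $\infty$ and $k$.
By~\eqref{eq:diff} and Lemma~\ref{lm:seg}(c),
\[
g^\infty-g^k=\lambda^k e^{\Psi_k},
\]
where the functions $\Psi_k(\xi,\delta,m)$ are holomorphic and uniformly bounded on a fixed complex
domain. The difference $D_k=\Delta^\infty-\Delta^k$ of the critical values equals the value of
$g^\infty-g^k$ at the critical point of $g^\infty$, up to $O(|\lambda|^{2k})$. So for large $k$ it has
the same form, and Cauchy's estimates give
\[
\partial_\delta D_k=D_k\,\bigl(k\,\partial_\delta\log\lambda+O(1)\bigr),\qquad D_k\ne0 .
\]
Let $m_k$ and $m_\infty$ be the two tangency parameters. Since $\Delta^\infty(0,m_k)=D_k(0,m_k)$,
Lemma~\ref{lm:tan}(b) gives $|m_k-m_\infty|\le7|D_k(0,m_k)|$. Therefore
\[
S^\infty-S^k=\partial_\delta D_k(0,m_k)+O(|m_k-m_\infty|)
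=D_k(0,m_k)\bigl(k\,\partial_\delta\log\lambda(0,m_k)+O(1)\bigr).
\]
This is non-zero for large $k$. Hence $S$ is not identically zero. By continuity, $S\ne0$ on some
cylinder $Z$ in the compact space of pairs $\sigma$.

\emph{Irrationality.} Every cylinder contains two pairs with the same past and different futures.
By~\eqref{eq:diff}, the difference of their functions $g_0$ has constant sign. So their values of
$m(\sigma)$ are different. Thus $m(\cdot)$ is continuous and is not constant on any cylinder. By
Baire's theorem it takes uncountably many values on $Z$.

By~\eqref{eq:ell}, the ratio $\ell_4/\ell_1$ is a positive analytic function of $m>0$, and it tends to
$0$ as $m\to0$. It is therefore non-constant, and it is rational for only countably many $m$.
\end{proof}

From now on we fix such a pair $\sigma$. We put $c_*=c^{m(\sigma)}$, and we write
\[
\gamma=\tfrac12\,g_0''(\xi_*;c_*)>0 .
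\]

\section{Proof of Theorem~\ref{th:1}}\label{sec:p1}

The proof rests on a rescaling lemma. Part (b) extends the passage from a symmetric couple of
tangencies to the map~\eqref{eq:H}.

\begin{lm}\label{lm:resc}
Let $\cP$ be an affine space of real $n$-periodic coefficient sequences which contains $c_*$. Suppose
that the differentials of $\Delta_{i_1},\dots,\Delta_{i_s}$, restricted to $\cP$, are linearly
independent at $c_*$. Let $\cF$ be the set of maps $H_c$ with $c$ in some neighbourhood of $c_*$ in
$\cP$.
\begin{itemize}
\item[(a)] $H_{c'}\in\cL(\cF)$ for every real $s$-periodic sequence $c'=(a'_i,M'_i)$ with all
$a'_i\neq0$.
\item[(b)] Suppose that $n$ is even and that all sequences in $\cP$ are symmetric. Then
$H_{c'}\in\cL(\cF)$ for every symmetric $2s$-periodic sequence $c'$ with all $a_i'>0$.
\end{itemize}
\end{lm}

\begin{proof}
We construct a periodic pattern that depends on a large integer $T$. It consists of \emph{critical
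sites} $k_i$, $i\in\Z$, and of finite words $w_i$ which fill the gaps between $k_i$ and $k_{i+1}$.
The functions of Lemma~\ref{lm:A} for the word $w_i$ are denoted by $F_i,G_i,A_i$. Below, $o(1)$
refers to $T\to\infty$.

\medskip
\emph{Step 1: the pattern.} Let $\sigma_T^\pm$ consist of the first $T$ signs of $\sigma^\pm$, and let
an arrow denote reversal. We use the fillers
\[
\phi_i=\mi\mi\,\varepsilon_i\,\mi\mi\,(\mi)^{e_i+n\alpha_i}\,(\pl\pl\mi\mi)^{n\beta_i},
\qquad \varepsilon_i\in\{+,-\},\quad 0\le e_i<n,\quad \alpha_i,\beta_i\ge1 .
\]

In case (a), put
\[
w_i=\sigma_T^+\,\phi_i\,\rev{\sigma_T^-},\qquad 1\le i\le s,
\]
and repeat these words periodically. Choose $k_1$ and the numbers $e_i$ so that $k_l\equiv i_l$
modulo $n$ for $1\le l\le s$, and so that the total period $K$ is a multiple of $n$.

In case (b), use the same words for $1\le i<s$, and add the two palindromes
\[
w_0=u_0\rev{u_0},\quad u_0=\sigma_T^-\phi_0,\qquad\qquad
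w_s=u_s\rev{u_s},\quad u_s=\sigma_T^+\phi_s .
\]
Place $w_0$ symmetrically with respect to the reflection $j\mapsto1-j$. Extend the pattern by this
reflection and by the reflection $j\mapsto K+1-j$ in the centre of $w_s$. The pattern is then
$K$-periodic, with $2s$ critical sites in each period. Choose the numbers $e_i$ so that
$k_l\equiv i_l$ modulo $n$ for $1\le l\le s$, and so that $n$ divides $K/2$.

In both cases all $w_i$ are words in the sense of Section~\ref{sec:prelim}. Up to distance $T$, each
critical site $k_1,\dots,k_s$ has the past $\sigma^-$ and the future $\sigma^+$. In case (b), the
sites $k_{1-l}=1-k_l$ carry the mirror images of these tangencies.

\medskip
\emph{Step 2: the couplings.} Evaluate $A_i$ at $c=c_*$ and $\xi=\xi'=\xi_*$. By
Lemma~\ref{lm:A}(a), we can choose $\varepsilon_i$ so that $A_i$ has the sign of $a_i'$. For the two
palindromes, $A_i>0$ holds automatically. By Lemma~\ref{lm:A}(c),
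\[
\log|A_i|=\Phi_i-\kappa_in\,(\alpha_i\ell_1+\beta_i\ell_4)
+O\bigl(\theta^{\min(\alpha_i,\beta_i)}\bigr).
\]
Here $\Phi_i=O(T)$ does not depend on $\alpha_i,\beta_i$. The factor $\kappa_i$ is $2$ for the
palindromes and $1$ for the other words.

The ratio $\ell_4/\ell_1$ is irrational. Hence, for every $R$, the set
$\{\alpha\ell_1+\beta\ell_4:\alpha,\beta\ge R\}$ meets every interval of length $1/R$ that lies far
enough to the right. Put $\tau=e^{-CT}$, where $C$ is a large constant. We can then choose
$\alpha_i,\beta_i$, tending to infinity with $T$, such that
\begin{equation}\label{eq:Alim}
A_i/\tau\to a_i' .
\end{equation}
The resulting words have length $O(T)$. The pattern is now fixed for each $T$.

\medskip
\emph{Step 3: the splitting parameters.} Once the hyperbolic segments have been solved for, the
left-hand side of~\eqref{eq:rec} at the site $k_i$ becomes
\[
E_i(\xi_-,\xi,\xi_+)=\xi^2-M_{k_i}+G_{i-1}(\xi_-,\xi)+F_i(\xi,\xi_+).
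\]
Here $\xi_-,\xi,\xi_+$ are the values of $x$ at $k_{i-1},k_i,k_{i+1}$. By Lemma~\ref{lm:seg}(c), the
function $E_i$ differs by $O(\theta^T)$ from $g_{k_i}(\xi;c)$, or from its mirror image. This
estimate holds on a fixed complex domain, and hence also for derivatives.

It follows that, for $c$ near $c_*$, the system
\[
\partial_\xi E_i(\xi^*_{i-1},\xi^*_i,\xi^*_{i+1})=0,\qquad i\in\Z,
\]
has a unique solution near $\xi_*$. This solution has the period of the pattern. Put
\[
\nu_i(c)=E_i(\xi^*_{i-1},\xi^*_i,\xi^*_{i+1}).
\]
For $1\le l\le s$ we have $\nu_l=\Delta_{i_l}+O(\theta^T)$ in the $C^1$ norm. By the independence
assumption and the inverse function theorem, there is a real $c_T\in\cP$ such that
\begin{equation}\label{eq:nu}
\nu_i(c_T)=-\tau^2M_i'/\gamma\quad(1\le i\le s),\qquad c_T-c_*=O(\theta^T+\tau^2).
\end{equation}

In case (b), both the pattern and the coefficients are symmetric. By uniqueness,
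$\xi^*_{1-i}=\xi_i^*$ and $\nu_{1-i}=\nu_i$, and the couplings of $w_{-i}$ and $w_i$ are equal. So in
both cases the equality in~\eqref{eq:nu} holds for \emph{all} $i$. This is the point at which one
parameter serves two tangencies.

From now on $c=c_T$. We have $\xi_i^*\to\xi_*$ and $\frac12\partial_\xi^2E_i\to\gamma$ at these
points. Moreover $T\,|c_T-c_*|\to0$. So, by Lemma~\ref{lm:A}(b), the limit~\eqref{eq:Alim} remains
true for $A_i(\xi_i^*,\xi_{i+1}^*)$ at $c=c_T$.

\medskip
\emph{Step 4: the rescaling.} At the site $k_i$ introduce coordinates $(X,P)$ by
\[
Q_i(X,P)=(x,p),\qquad x=\xi_i^*+\frac\tau\gamma X,\qquad
p=G_{i-1}(\xi_{i-1}^*,x)+\frac{\tau^2}\gamma P .
\]
For large $T$, the map $Q_i$ is an embedding of any given disc. Its Jacobian is the constant
$\tau^3/\gamma^2$.

Suppose that $x'=\xi_{i+1}^*+\tau X'/\gamma$ satisfies
\[
x^2-M_{k_i}+p+F_i(x,x')=0 .
\]
Then the orbit of $(x,p)$ follows the hyperbolic segment of $w_i$ with boundary values $x,x'$. It
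arrives at the site $k_{i+1}$ at the point $(x',G_i(x,x'))$.

The displayed equation can be written as $E_i(\xi_{i-1}^*,x,x')+\tau^2P/\gamma=0$. We expand it using
Step 3 and Lemma~\ref{lm:A}(a),(b), and we multiply by $\gamma/\tau^2$. This gives
\[
-M_i'+X^2+a_i'X'+P+o(1)=0 .
\]
The new second coordinate is
\[
P'=\frac\gamma{\tau^2}\bigl(G_i(x,x')-G_i(\xi_i^*,x')\bigr)=a_i'X+o(1).
\]
Both errors are holomorphic, and they tend to zero uniformly on bounded subsets of $\C^3$. Since
$a_i'\ne0$, the first equation can be solved for $X'$. Thus the passage from $k_i$ to $k_{i+1}$,
written in the coordinates $Q_i$ and $Q_{i+1}$, converges to $h_{a_i',M_i'}$. The convergence is
$C^\infty$ on compact sets.

Composing over one period of the pattern, we find that the passage from $k_1$ to $k_1+K$ converges to
$H_{c'}$ in the coordinates $Q_1$. This passage is conjugate to $H_{c_T}^{K/n}$ by a symplectic
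diffeomorphism of the plane. Hence $H_{c'}\in\cL(\cF)$.
\end{proof}

Let $\cP_N$ be the space of all symmetric $2N$-periodic real sequences. The next lemma shows that
this space, which is produced by $N$ couples, has room for one couple more.

\begin{lm}\label{lm:rank}
The differential of $(\Delta_1,\dots,\Delta_{2N})$, restricted to $\cP_N$, has rank at least $N+1$ at
$c_*$.
\end{lm}

\begin{proof}
Identify $\R^{2N}$ with the space of $2N$-periodic sequences, and put
\[
(Vz)_i=\sum_jv_jz_{i+j}.
\]
By~\eqref{eq:v}, $\|V-\mathrm{Id}\|\le6/7$ in the supremum norm, so $V$ is invertible. Let $Y$ be the
$N$-dimensional subspace of sequences with $z_{1-j}=z_j$.

By~\eqref{eq:mel}, the variations of the $M_j$ show that the image of the differential contains
$V(Y)$. By~\eqref{eq:S} and $S(\sigma)\ne0$, the image also contains the sequence $\zeta_i=(-1)^i$.
This sequence is an eigenvector of $V$. It does not belong to $Y$, because $\zeta_{1-j}=-\zeta_j$.
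Hence $\zeta\notin V(Y)$.
\end{proof}

We now prove Theorem~\ref{th:1} by induction on $N$, where $2N$ is the period of $c$.

For $N=1$, apply Lemma~\ref{lm:resc}(b) with $n=2$, $s=1$, and the line $\cP=\{c^m\}$. The
independence assumption holds by Lemma~\ref{lm:tan}(b). The maps in $\cF$ are squares of maps in
$\cH$, so $\cL(\cF)\subset\cL(\cH)$.

Suppose that the theorem holds for $N$. Then $H_c\in\cL(\cH)$ for all $c\in\cP_N$ near $c_*$. By
Lemma~\ref{lm:rank}, we can apply Lemma~\ref{lm:resc}(b) to $\cP_N$ with $s=N+1$. Together with
Lemma~\ref{lm:L}, this gives the theorem for $N+1$. \qed

\begin{remark}\rm
The order of the limits matters. In a given H\'enon map, the new coefficients $a_i'$ take only
discrete values, and they cannot be tuned to produce a tangency exactly. They are tuned exactly only
in the limit family. There the next renormalization is chosen first. It then persists for all
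sufficiently good approximations, by Lemma~\ref{lm:L}.
\end{remark}

\section{Proof of Theorem~\ref{th:2}}\label{sec:p2}

For a real polynomial $q$, put $h_q(x,p)=(q(x)-p,\,x)$. Let $\mathcal G$ be the set of all finite
compositions of maps $h_q$ with $\deg q\le2$.

The map $h_0$ is the rotation by $\pi/2$, and $h_q$ is the composition of $h_0$ with the shear
$(x,p)\mapsto(x,p-q(x))$. Hence $\mathcal G$ is a group. It contains all shears of degree at most $2$
and all affine symplectic maps.

\begin{lm}\label{lm:G}
$\mathcal G\subset\cL(\cH)$.
\end{lm}

\begin{proof}
Let $s\ge1$. Apply Lemma~\ref{lm:resc}(a) to $\cP_s$, which is possible by Lemma~\ref{lm:rank}. By
Theorem~\ref{th:1} and Lemma~\ref{lm:L}, we get $H_{c'}\in\cL(\cH)$ for every real $s$-periodic $c'$
with non-zero $a_i'$.

Now consider a composition $h_{q_s}\circ\dots\circ h_{q_1}$. Since $\cL(\cH)$ is closed, we may assume
that
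\[
q_j(x)=b_j-d_j(x-t_j)^2,\qquad d_j\ne0 .
\]
The composition corresponds to the $s$-periodic recurrence $x_{j+1}+x_{j-1}=q_j(x_j)$. Put
$\rho_j=d_j^{-1/3}$, substitute $x_j=t_j+\rho_jX_j$, and multiply the $j$-th equation by $\rho_j$. We
obtain~\eqref{eq:rec} with
\[
a_j'=\rho_j\rho_{j+1},\qquad M_j'=\rho_j(b_j-t_{j-1}-t_{j+1}).
\]
So the composition is affinely conjugate to $H_{c'}$, and Lemma~\ref{lm:L} applies.
\end{proof}

\begin{lm}\label{lm:AL}
Every shear $(x,p)\mapsto(x,p+q(x))$ with polynomial $q$ is a limit of elements of $\mathcal G$, in
the $C^\infty$ topology on compact sets.
\end{lm}

\begin{proof}
Let $W$ be the set of real polynomials $B(x,p)$ with the following property. There is a family
$g_t\in\mathcal G$, polynomial in $(t,x,p)$, such that $g_0=\mathrm{Id}$ and
$\partial_tg_t|_{t=0}$ is the Hamiltonian vector field of $B$.

Composing families and rescaling $t$ shows that $W$ is a vector space. Conjugating families shows
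that $B\circ\varphi\in W$ whenever $B\in W$ and $\varphi\in\mathcal G$. Translations show that $W$
contains all polynomials of degree at most $1$.

Suppose that $W$ contains all polynomials of degree at most $d$, where $d\ge1$. Then it contains
\[
(p+x^2)x^{d-1}-px^{d-1}=x^{d+1}.
\]
By linear changes of coordinates, it contains the $(d+1)$-th power of every linear form. These powers
span the homogeneous polynomials of degree $d+1$. By induction, $W$ contains all polynomials.

The given shear is the time-one map of a polynomial Hamiltonian $B(x)$, whose flow is complete on
$\C^2$. Let $g_t$ be a family for $B$ as above. It is a consistent one-step method for this flow.
Hence $(g_{1/k})^k$ converges to the shear as $k\to\infty$, uniformly on compact subsets of $\C^2$.
Cauchy's estimates give the $C^\infty$ convergence.
\end{proof}

By Lemmas~\ref{lm:L}, \ref{lm:G} and~\ref{lm:AL}, the set $\cL(\cH)$ contains every finite
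composition of maps $h_q$, with polynomials $q$ of arbitrary degrees. Turaev's approximation
theorem~\cite{Tu03} states that the restrictions of these compositions to $\D$ are dense in $\cE$.
This proves Theorem~\ref{th:2}. \qed

\section{Proof of Theorems~\ref{th:3} and~\ref{th:4}}\label{sec:p34}

\subsection{Proof of Theorem~\ref{th:3}}

We use the classical rescaling lemma for a single round near a quadratic tangency~\cite{MR97,GST07}.

\medskip
\noindent\emph{Let $\{f_\mu\}$ satisfy \textup{\textsf{[A,B]}}. For every $m\in\R$, every closed disc
$D$ and every $r\ge1$, there are parameters $\mu_k\to0$ and renormalized iterates of $f_{\mu_k}$ on
$D$ which converge to $H_m$ in the $C^r$ topology.}
\medskip

In some versions of this lemma the Jacobian of the rescaling is only asymptotically constant. It is
made exactly constant by replacing the second coordinate by the integral of the normalized Jacobian
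along vertical lines. This does not change the limit.

Let $\cF=\{f_\mu:|\mu|<\mu_0\}$. The lemma says that $\cH\subset\cL(\cF)$. By Lemma~\ref{lm:L},
$\cL(\cH)\subset\cL(\cF)$. Now Theorem~\ref{th:3} follows from Theorem~\ref{th:2}. \qed

\subsection{Proof of Theorem~\ref{th:4}}

Let $I$ be an open interval in which generically unfolding quadratic homoclinic tangencies are dense.
Choose a countable base $\mathcal U_1,\mathcal U_2,\dots$ of non-empty open subsets of $\cE$. Let
$I_k$ be the set of $\mu\in I$ for which $f_\mu$ has a renormalized iterate in $\mathcal U_k$.

The set $I_k$ is open, because the same embedding $Q$ and the same number of iterations work for
nearby parameters. By Theorem~\ref{th:3}, its closure contains every tangency parameter in question.
So $I_k$ is dense in $I$. The intersection $\bigcap_kI_k$ is therefore residual in $I$, and it
consists of universal maps.

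It remains to find such intervals. Duarte~\cite{Du08} proved that, under \textsf{[A,B]}, there are
open parameter intervals accumulating at $\mu=0$ in which generically unfolding quadratic homoclinic
tangencies are dense. This completes the proof. \qed

\section{Some examples}\label{sec:ex}

The two examples below prove Corollary~\ref{cor}.

\subsection{The H\'enon family}

Take $\sigma^-=\sigma^+=\pl(\mi)^\infty$ in Lemma~\ref{lm:tan}. The curves
\[
p=x_{-1}(x)\qquad\text{and}\qquad p=m-x^2-x_1(x)
\]
are then arcs of the unstable and stable manifolds of the fixed point $x=p=-1-\sqrt{1+m}$. Their
vertical distance is $g_0$. By Lemma~\ref{lm:tan}, they have a quadratic tangency at
$m(\sigma)\in(5.3,6)$, and this tangency unfolds generically. So \textsf{[A,B]} hold, and
Theorem~\ref{th:4} gives intervals accumulating at $m(\sigma)$ in which $H_m$ is universal for a
residual set of $m$.

In particular, there is a single quadratic polynomial map of the plane whose renormalized iterates
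approximate every symplectic embedding of the disc.

\subsection{The standard family}

Duarte~\cite{Du94} proved that there is $K_0$ such that the parameters at which the standard family
generically unfolds a quadratic homoclinic tangency are dense in $(K_0,\infty)$. By
Theorem~\ref{th:4}, the standard map is universal for a residual set of $K>K_0$.

The proof gives slightly more. Let $\mathcal U\subset\cE$ be any non-empty open set. Then the standard
map has a renormalized iterate in $\mathcal U$ for an open and dense set of $K>K_0$. So every property
that is robust for some symplectic embedding of the disc holds for a renormalized iterate of the
standard map, for an open and dense set of large parameters.

\end{document}
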